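\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\bk}{\mathbf{k}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\aF}{\mathbb{F}}
\newcommand{\VI}{\mathrm{VI}}
\newcommand{\VA}{\mathrm{VA}}
\newcommand{\GL}{\mathbf{GL}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\rR}{\mathrm{R}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\Pol}{\mathrm{Pol}}
\newcommand{\pol}{\mathrm{pol}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\reg}{reg}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
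\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\alph{enumi}}

\title{$\VI$-modules in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Nagpal proved a shift theorem for finitely generated $\VI$-modules over noetherian rings in which the order $q$ of the base field is invertible. We prove a shift theorem over every noetherian ring, for every module presented in finite degrees. It implies that regularity and local cohomology are bounded in terms of $q$ and the degrees of a presentation, and that Hilbert functions are eventually polynomial in $n$ and $q^n$. We also determine the Krull filtration in describing characteristic. This proves the strong artinian conjecture of generic representation theory, in the ``extremely strong'' form proposed by Djament.
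\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\aF=\mathbb{F}_q$ be a finite field of characteristic $p$, and let $\bk$ be a commutative noetherian ring. A {\bf $\VI$-module} is a functor from the category $\VI$ of finite dimensional $\aF$-vector spaces and linear injections to $\bk$-modules. Allowing all linear maps gives the category $\VA$ and the notion of a {\bf $\VA$-module}. Nagpal \cite{Nag} described the structure of finitely generated $\VI$-modules when $p$ is invertible in $\bk$. The goal of this paper is to do so with no assumption on $\bk$. The easiest of our results to state is the following extension of \cite[Theorem~1.1]{Nag}.

\begin{theorem}[Growth of dimension]\label{intro:dim}
Let $\bk$ be any field, and let $M$ be a finitely generated $\VI$-module. There is a polynomial $h\in\mathbb{Q}[x,y]$ such that $\dim_{\bk}M(\aF^n)=h(n,q^n)$ for $n\gg0$. If $M$ extends to a $\VA$-module, the equality holds for all $n\ge0$.
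\end{theorem}

This follows from a structure theorem for the {\bf shifts} $\Sigma^XM(V)=M(X\oplus V)$. When $p$ is invertible, Nagpal's shift theorem \cite[Theorem~1.2]{Nag} says that a large shift of $M$ has a finite filtration by induced modules. These have the form $V\mapsto\bigoplus_W\rho(W)$, where $W$ runs over the $d$-dimensional subspaces of $V$ and $\rho$ is a representation of $\GL_d$. The module $V\mapsto V$ shows that this fails for $\bk=\aF$, so more building blocks are needed. We use the modules
\[
\omega(F)(V)=\bigoplus_{W\subset V,\ \dim W=d}F(V,W),
\]
where $F$ is a functor of the pair $(V,W)$ that is polynomial in the directions transverse to $W$; see \S\ref{sec:induced}. We call them {\bf polynomially induced}. A module with a finite filtration by polynomially induced modules is {\bf polynomially semi-induced}.

\begin{theorem}[The shift theorem]\label{intro:shift}
For each $t$ there is an integer $c(q,t)$ with the following property. Let $\bk$ be any commutative noetherian ring, and let $M$ be a $\VI$-module generated in degrees $\le d$ and related in degrees $\le t$, where $d\le t$. If $\dim X\ge c(q,t)$, then there is an exact sequence
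\[
0\to\Sigma^XM\to I^1\to I^2\to\cdots\to I^{d+1}\to0
\]
with each $I^i$ polynomially semi-induced. If $M$ is finitely generated, the $I^i$ can be taken finitely generated.
\end{theorem}

When $p$ is invertible, such a sequence forces $\Sigma^XM$ itself to be semi-induced (Remark~\ref{rem:recover}). So we recover Nagpal's theorem, and extend it to modules that are not finitely generated. In general the resolution cannot be replaced by a filtration (Example~\ref{ex:nofiltration}).

\subsection{Idea behind the proof}
Nagpal's induction takes coinvariants of $M(X\oplus V)$ under unipotent groups such as $\Hom(X,V)$, and this is not exact in characteristic $p$. We use annihilators instead. The module $M(X\oplus V)$ is a module over the commutative group algebra $\bk[\Hom(X,V)]$, and each subspace $W\subset X$ determines an ideal $\fp_W$ of this algebra. We say that $M$ has level at most $d$ if it is killed by a product of ideals $\fp_W$ with $\dim W\le d$. The proof is an induction on the level, with two ingredients.
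\begin{enumerate}
\item Up to modules of lower level, every submodule of $\omega(F)$ has the form $\omega(F')$ (Proposition~\ref{prop:sub}). The reason is that products of difference operators separate the summands $F(V,W)$.
\item Up to torsion, every module of level at most $d$ is a subquotient of a sum of polynomially induced modules of level at most $d$ (Corollary~\ref{cor:subquotient}). This comes from an Artin--Rees lemma that is uniform in $V$.
\end{enumerate}

\subsection{Consequences of the shift theorem}
Write $\Gamma(M)$ for the torsion submodule of $M$. The next result removes the hypothesis on the characteristic from \cite[Theorems~1.6 and~1.7]{Nag}. It also answers, over every noetherian ring, the question in \cite[\S1.4]{Nag} of bounding torsion in terms of the degrees of a presentation.

\begin{theorem}[Local cohomology and regularity]\label{intro:reg}
In the setting of Theorem~\ref{intro:shift}, the module $\rR^i\Gamma(M)$ vanishes in degrees $\ge c(q,t)$, and is zero for $i>d+1$. It is finitely generated if $M$ is. The Castelnuovo--Mumford regularity of $M$ is at most $c(q,t)$.
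\end{theorem}

The {\bf Krull filtration} of a noetherian abelian category $\cA$ is defined as follows: $\cK_{-1}=0$, and $\cK_d$ consists of the objects that have finite length in $\cA/\cK_{d-1}$. The Krull dimension of an object is the least $d$ for which it lies in $\cK_d$. Let $\pol_d$ be the category of functors $F$ as above whose values are finitely generated.

\begin{theorem}[The Krull filtration]\label{intro:krull}
Let $\bk$ be a field of characteristic $p$. Let $\cA$ be the category of finitely generated $\VA$-modules, or the category of finitely generated $\VI$-modules modulo torsion. Then $\omega$ induces an equivalence $\pol_d\cong\cK_d/\cK_{d-1}$ for every $d\ge0$. The module $\bk[\Hom(\aF^d,-)]$ has Krull dimension exactly $d$.
\end{theorem}

For $\VA$-modules over $\bk=\aF$, the last sentence is the strong artinian conjecture; see \cite[Conjecture~6.8]{Kuhn} and \cite{Pow3}. The equivalence gives Djament's \emph{conjecture artinienne extr\^emement forte} \cite{Dj1}; see Remark~\ref{rem:djament}. The case $d=0$ shows that, in describing characteristic, the irreducible generic $\VI$-modules are exactly the restrictions of the irreducible $\VA$-modules.

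\subsection{Relations to other works}
For $p$ invertible and $M$ finitely generated, Gan and Li \cite{GL} made Nagpal's theorem effective. If $t_0$ and $t_1$ are the degrees of generation and relation, they show that a shift by $t_0+t_1$ suffices and that the regularity is at most $t_0+t_1-1$. They left open whether the shift theorem holds for modules presented in finite degrees. The later papers \cite{Nag2,GT,Gan} also study $\VI$-modules with $p$ invertible.

In describing characteristic, local noetherianity is due to Putman--Sam \cite{PS} and Sam--Snowden \cite{SS}, and we use it. The strong artinian conjecture is recorded as open in \cite[\S1.2.2]{Gan}. For $q=2$, the projectives with $d=2$ and $d=3$ were analyzed by Powell \cite{Pow1} and Djament \cite{Dj3} respectively. The functor $\omega$ and the categories of pairs are Djament's \cite{Dj1}. The closest predecessors of Proposition~\ref{prop:sub} are Powell's simplicity theorem \cite{Pow2} and its generalization in \cite{Dj2}. For $q=2$, these describe the subobjects of $\omega(F)$ modulo the functors that are nilpotent for Powell's operator $\tilde\nabla_d$.

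Several other ideas are borrowed. Building a complex by iterating an embedding theorem follows \cite{Nag}. Sam and Snowden use Artin--Rees arguments for twisted commutative algebras in \cite[\S4]{SS2}. The condition that defines the level is a partial difference equation in the sense of Austin \cite{Aus}, although we use none of his results.

\subsection{Further comments and questions}
Our proof gives no explicit value of $c(q,t)$. The bound of Gan and Li on regularity does not extend to describing characteristic: Example~\ref{ex:quadratic} shows that regularity can grow quadratically in $t$.

\begin{question}
For fixed $q$, can $c(q,t)$ be taken to be a polynomial in $t$?
\end{question}

\subsection{Outline of the paper}
We fix notation in \S\ref{sec:overview}, and study polynomially induced modules in \S\ref{sec:induced}. The level and the main argument are in \S\ref{sec:shift}. The proofs of the four theorems above are completed in \S\ref{sec:consequences}.

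\section{Overview of $\VI$-modules and $\VA$-modules}\label{sec:overview}

\subsubsection*{Notation}
Vector spaces are finite dimensional and over $\aF$, and $\Hom(X,V)$ is the group of all linear maps. For $\lambda\in X^*$ and $v\in V$, we write $\lambda v$ for the map $x\mapsto\lambda(x)v$. The action of a morphism $f$ on a module is written $f_\star$. We regard $\VA$-modules as $\VI$-modules by restriction. We let $\deg M$ be the least $n\ge-1$ such that $M(V)=0$ for $\dim V>n$, and call $M$ {\bf finitely supported} if $\deg M<\infty$. We put $\cI(X)=\bk[\Hom_{\VI}(X,-)]$.

We use freely that submodules of finitely generated $\VI$-modules are finitely generated \cite{PS,SS}.

\subsection{Homology}
Let $\rH_0^{\VI}(M)(V)$ be the quotient of $M(V)$ by the images of the $M(U)$ with $U\subsetneq V$. Let $\rH_i^{\VI}$ be the left derived functors, and put
\[
t_i(M)=\deg\rH_i^{\VI}(M),\qquad \reg M=\sup_{i\ge0}\,(t_i(M)-i).
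\]
We say that $M$ is generated in degrees $\le d$ if $t_0(M)\le d$, and related in degrees $\le t$ if $t_1(M)\le t$. It is {\bf presented in finite degrees} if $t_0(M)$ and $t_1(M)$ are finite.

The long exact sequence gives the following facts. If two terms of a short exact sequence have finite regularity, so does the third. If $M$ is presented in finite degrees and $N\subset M$ is generated in finite degrees, then $M/N$ is presented in finite degrees. Finally, $t_0(N)\le\max(t_0(M),t_1(M/N))$.

The groups $\rH_i^{\VI}(M)(V)$ are computed by the bar complex
\[
B_i(M)(V)=\bigoplus_{U_0\subsetneq U_1\subsetneq\cdots\subsetneq U_i=V}M(U_0),
\]
whose differential is the alternating sum of the maps that omit $U_j$ for $j<i$. Indeed, this complex is exact in $M$ and has the correct $\rH_0$. For $M=\cI(X)$ it is a sum, over injections $f\colon X\to V$, of the augmented chain complexes of the posets of proper subspaces containing $f(X)$. Each of these posets is empty or has a least element, so the higher homology vanishes.

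In particular, $t_i(M)$ depends only on the underlying functor to abelian groups. If $M$ is concentrated in one degree, the Solomon--Tits theorem gives $t_i(M)\le i+\deg M$. Hence finitely supported modules have finite regularity, as in \cite[\S5.2]{Nag}.

\subsection{Local cohomology}
An element of a $\VI$-module is {\bf torsion} if some injection kills it. The torsion elements form the submodule $\Gamma(M)$. It is finitely supported when $M$ is finitely generated. Part (b) below is a case of a criterion of Djament \cite[Proposition~1.1]{Dj4}.

\begin{lemma}\label{lem:gamma}
Let $M$ be a $\VI$-module.
\begin{enumerate}
\item If $M$ is finitely supported, then $\rR^i\Gamma(M)=0$ for $i>0$.
\item If $M$ extends to a $\VA$-module, then $\rR^i\Gamma(M)=0$ for $i\ge0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $T_n=\cI(X)/\cI(X)_{\ge n}$. We have $\Gamma(M)(X)=\varinjlim\Hom(T_n,M)$, and so $\rR^i\Gamma(M)(X)=\varinjlim\Ext^i(T_n,M)$.

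The module $\cI(X)_{\ge n}$ has a resolution by sums of projectives $\cI(Y)$ with $\dim Y\ge n$. Thus $\Ext^i(T_n,M)=\Ext^i(\cI(X),M)$ when $n>\deg M$, which gives (a).

For (b), take $\dim Y\ge n$, so that $\Sigma^YT_n=0$. Let $\eta\colon\id\to\Sigma^Y$ be the natural map of exact functors. For $\xi\in\Ext^i(T_n,M)$ we have $\eta_M\circ\xi=\Sigma^Y(\xi)\circ\eta_{T_n}=0$. The projections $Y\oplus V\to V$ split $\eta_M$, so $\xi=0$.
\end{proof}

\subsection{The algebras $P_X$}
Let $P_X(V)=\bk[\Hom(X,V)]$, a commutative group algebra with unit $1=[0]$. Then $P_X$ is a $\VA$-module. As a $\VI$-module it is $\bigoplus_{K\subset X}\cI(X/K)$, so it is finitely generated and projective, and it contains $\cI(X)$. For $m\in M(X)$ and $a=\sum a_\phi[\phi]\in\cI(X)(V)$, put $a_\star m=\sum a_\phi\phi_\star m$. If $M$ is a $\VA$-module, this makes sense for all $a\in P_X(V)$.

For $W\subset X$, let $\fp_W$ be the kernel of the restriction map $P_X\to P_W$. The ideal $\fp_W(V)$ is generated by the elements $[u]-1$ with $u|_W=0$. Hence it is generated by the elements $[\lambda v]-1$ with $\lambda\in W^\perp$ and $v\in V$. Sums, products and intersections of ideals are taken for each $V$ separately. We have
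\begin{equation}\label{eq:sum}
\fp_{W\cap W'}=\fp_W+\fp_{W'}.
\end{equation}
If $p$ is nilpotent in $\bk$, then each $\fp_W(V)$ is nilpotent, with an exponent that depends on $V$. If $p$ is invertible, then $\fp_W(V)$ is generated by an idempotent.

\section{Polynomially induced and semi-induced modules}\label{sec:induced}

Let $\VA_d$ be the category of pairs $(V,W)$ with $W\subset V$ and $\dim W=d$. A morphism $(Y,W)\to(V,W')$ is a linear map $f\colon Y\to V$ with $f(W)=W'$. A functor $F$ from $\VA_d$ to $\bk$-modules is {\bf polynomial of degree $\le s$} if
\begin{equation}\label{eq:poly}
\sum_{A\subset\{0,\dots,s\}}(-1)^{|A|}F(f+u_A)=0,\qquad\text{where } u_A=\sum_{i\in A}u_i,
\end{equation}
for every such $f$ and all $u_0,\dots,u_s\colon Y\to V$ that vanish on $W$. Equivalently, for every $f$, the linear extension of $u\mapsto F(f+u)$ kills the $(s+1)$st power of the augmentation ideal of $\bk[\Hom(Y/W,V)]$. For $d=0$ this is the usual notion of a polynomial $\VA$-module.

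Having degree $\le s$ passes to subquotients and direct sums. We write $\Pol_d$ for the abelian category of polynomial functors on $\VA_d$, and $\pol_d$ for the subcategory of those with finitely generated values.

For any functor $F$ on $\VA_d$, put $\omega(F)(V)=\bigoplus_WF(V,W)$. This is a $\VA$-module: a linear map $f$ acts on $F(V,W)$ by $F(f)$ if $f|_W$ is injective, and by zero otherwise. The functor $\omega$ is exact. We write $y_W$ for the component of $y\in\omega(F)(V)$ in $F(V,W)$. The polynomially induced modules are the $\omega(F)$ with $F\in\Pol_d$ for some $d$. Induced modules arise from the functors $F(V,W)=\rho(W)$, which have degree $0$.

\begin{lemma}\label{lem:basic}
Let $F\in\Pol_d$ have degree $\le s$.
\begin{enumerate}
\item $F(V,W)$ is spanned by the images of the $F(V',W)$ with $W\subset V'\subset V$ and $\dim V'\le d+s$. In particular, $\omega(F)$ is finitely generated if $F\in\pol_d$.
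\item If $p$ is invertible in $\bk$, then $\omega(F)$ is induced.
\item $\Sigma^X\omega(F)\cong\bigoplus_{e\le d}\omega(F_e)$ as $\VI$-modules, for some $F_e\in\Pol_e$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\id_V=\pi+\sum_iu_i$, where $\pi$ is a projection onto $W$ and the $u_i$ have rank one and vanish on $W$. Expand $[\sum u_i]=\prod(1+([u_i]-1))$, and discard the terms with more than $s$ factors $[u_i]-1$. This expresses $F(\id_V)$ as a combination of the $F(\pi+u_A)$ with $|A|\le s$, which proves (a).

If $p$ is invertible, the augmentation ideals are idempotent, so $F$ has degree $\le0$. Then $F(\id_V)=F(\pi)$, and $F(W,W)\to F(V,W)$ is an isomorphism. This proves (b).

For (c), let $F_e(V,W')$ be the sum of the $F(X\oplus V,W)$ over those $W$ whose projection to $V$ is $W'$. A morphism $f$ of $\VA_e$ acts through $\id_X\oplus f$, which is injective on $W\subset X\oplus W'$. If $u$ vanishes on $W'$, then $0\oplus u$ vanishes on $W$. So $F_e$ has degree $\le s$.
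\end{proof}

\begin{example}\label{ex:standard}
Let $W\subset X$ with $\dim W\le d$, and let $n\ge1$. Choosing a complement $C$ of $W$ gives $P_X/\fp_W^n\cong P_W\otimes G$, where $G=P_C/\fp_0^n$ is a polynomial $\VA$-module of degree $<n$. Define $F_e\in\pol_e$ by $F_e(V,W')=\bk[\mathrm{Surj}(W,W')]\otimes G(V)$. Sorting the maps $W\to V$ by their image gives an isomorphism of $\VI$-modules
\[
P_X/\fp_W^n\cong\bigoplus_{e\le d}\omega(F_e).
\]
The terms with $e<d$ form a $\VA$-submodule of $P_X/\fp_W^n$, and the quotient $\VA$-module is $\omega(F_d)$.
\end{example}

Polynomially induced modules need not be homology acyclic. The next proposition is the substitute. Its first step is essentially a computation of Lusztig \cite{Lus}.

\begin{proposition}\label{prop:reg}
If $F\in\Pol_d$ has degree $\le s$, then $\reg\omega(F)\le d+s$. In particular, polynomially semi-induced modules have finite regularity and are presented in finite degrees.
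\end{proposition}
\begin{proof}
Put $G(U)=F(\aF^d\oplus U,\aF^d)$, a $\VA$-module of degree $\le s$. Choose a complement $C_W$ to each $d$-dimensional $W\subset V$. Subspaces of $V$ containing $W$ correspond to subspaces of $C_W$, so $B_\bullet(\omega(F))(V)\cong\bigoplus_WB_\bullet(G)(C_W)$. Therefore
\begin{equation}\label{eq:reg}
\reg\omega(F)\le d+\reg G.
\end{equation}
It remains to show that $\reg G\le s$ for every $\VA$-module $G$ of degree $\le s$. We may treat all modules as functors to abelian groups. Let $\Id$ be the functor $V\mapsto V$. Tensor products in this proof are over $\mathbb{F}_p$.

\emph{Step 1: $\reg\Id\le1$.} Fix a complete flag $V_0\subset\cdots\subset V_n=V$, and filter $B_\bullet(\Id)(V)$ by intersecting the coefficient group $U_0$ with the $V_j$. Let $\mathcal P_j$ be the poset of proper subspaces $U$ with $U\cap V_j\not\subset V_{j-1}$. The $i$th homology of the $j$th graded piece is $\widetilde\rH_{i-1}(\mathcal P_j;V_j/V_{j-1})$. For $j<n$, the inclusions $U\supset U\cap V_j\subset V_j$ contract $\mathcal P_j$. The poset $\mathcal P_n$ is that of the proper nonempty affine subspaces of an affine $(n-1)$-space. It is the proper part of a geometric lattice of rank $n$, so its reduced homology lies in degree $n-2$ \cite{Fol}. Thus $\rH_i^{\VI}(\Id)(V)=0$ unless $n=i+1$.

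\emph{Step 2: $\reg\Id^{\otimes s}\le s$.} We show that $t_i(M\otimes\Id)\le i+r+1$ for every $\VI$-module $M$ over $\mathbb{F}_p$ with $\reg M\le r$. The module $\cI(X)\otimes\Id$ is $\omega(F)$ for $F(V,W)=\mathbb{F}_p[\mathrm{Iso}(X,W)]\otimes V$. The corresponding $G$ is a sum of a constant module and copies of $\Id$. So \eqref{eq:reg} and Step 1 give $\reg(\cI(X)\otimes\Id)\le\dim X+1$.

Now choose an exact sequence $0\to K\to L\to M\to0$, where $L$ is a sum of modules $\cI(X)$ with $\dim X\le r$. Then $\reg K\le r+1$. By induction on $i$,
\[
t_i(M\otimes\Id)\le\max\big(t_i(L\otimes\Id),\,t_{i-1}(K\otimes\Id)\big)\le i+r+1,
\]
where the second term is absent for $i=0$.

\emph{Step 3: the general case.} Take $\bk=\mathbb{Z}$. We prove $t_i(G)\le i+s$ by induction on $s$, and for fixed $s$ by induction on $i$. If $s=0$, then $G$ is constant and the claim is clear. Let $s\ge1$. For $y\in G(X)$, the map $P_X\to G$, $a\mapsto a_\star y$, kills $\fp_0^{s+1}$. The module $\fp_0^s/\fp_0^{s+1}$ is a quotient of $\Hom(X,-)^{\otimes s}$, via $u_1\otimes\cdots\otimes u_s\mapsto\prod([u_j]-1)$. Summing over all $X$ and $y$, we get a map $D\to G$, where $D$ is a sum of copies of $\Id^{\otimes s}$. Its cokernel $C$ has degree $\le s-1$, and its kernel $K\subset D$ has degree $\le s$. Hence $t_i(G)\le\max(t_i(C),t_i(D),t_{i-1}(K))\le i+s$.
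\end{proof}

\section{The shift theorem}\label{sec:shift}

\subsection{The level of a module}
An element $\phi\in\Hom(X,V)$ acts on $X\oplus V$ by $(x,v)\mapsto(x,v+\phi(x))$. For a $\VI$-module $M$, this makes $M(X\oplus V)$ a module over the ring $P_X(V)$. For $m\in M(X)$ and $a\in P_X(V)$, we write $a\cdot m$ for the action of $a$ on the image of $m$. Thus
\[
a\cdot m=\sum_\phi a_\phi\,(\id,\phi)_\star m\in M(X\oplus V).
\]
This should be distinguished from $a_\star m\in M(V)$.

For $d\ge-1$, a {\bf $d$-ideal} of $P_X$ is a product $\fp_{W_1}\cdots\fp_{W_r}$ with $r\ge0$ and $\dim W_j\le d$. Repetitions are allowed, and the empty product is $P_X$. We say that $M$ has {\bf level $\le d$} if for every $X$ there is a $d$-ideal $\fb\subset P_X$ such that
\[
\fb(V)\,M(X\oplus V)=0\qquad\text{for }\dim V\gg0.
\]
A product of $d$-ideals is a $d$-ideal. So the modules of level $\le d$ are closed under subquotients and extensions. A module has level $\le-1$ if and only if it is finitely supported.

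\begin{lemma}\label{lem:level}
Let $F\in\Pol_d$ have degree $\le s$.
\begin{enumerate}
\item The summand $F(X\oplus V,W)$ of $\omega(F)(X\oplus V)$ is killed by $\fp_{\overline W}(V)^{s+1}$, where $\overline W$ is the projection of $W$ to $X$. Hence $\omega(F)$ has level $\le d$.
\item No nonzero submodule of $\omega(F)$ has level $\le d-1$.
\end{enumerate}
Every $\VI$-module generated in degrees $\le d$ has level $\le d$.
\end{lemma}
\begin{proof}
If $u\colon X\to V$ vanishes on $\overline W$, then $\tilde u(x,v)=(0,u(x))$ vanishes on $W$. The element $[u]$ acts on $F(X\oplus V,W)$ by $F(\id+\tilde u)$. So the first assertion of (a) follows from \eqref{eq:poly}. For the second, take the product of the $\fp_{\overline W}^{s+1}$ over all $\overline W\subset X$ of dimension $\le d$. The last sentence of the lemma follows, because such a module is a quotient of a sum of modules induced from degrees $0,\dots,d$.

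For (b), let $y\in\omega(F)(X)$ have $y_W\neq0$, and let $\fp_{W_1}\cdots\fp_{W_r}$ be a $(d-1)$-ideal. Choose $\lambda_j\in W_j^\perp$ that do not vanish on $W$, and independent vectors $v_1,\dots,v_r\in V$. For $A\ne\emptyset$, the map $\sum_{j\in A}\lambda_jv_j$ does not vanish on $W$. So the component of $\prod_j([\lambda_jv_j]-1)\cdot y$ at $W\oplus0$ is the image of $\pm y_W$. This is nonzero, since $(X,W)\to(X\oplus V,W)$ has a retraction in $\VA_d$.
\end{proof}

\subsection{Submodules of polynomially induced modules}
For a $\VI$-submodule $N\subset\omega(F)$, let $F_N\subset F$ be the subfunctor generated by all components of all elements of $N$. Then $N\subset\omega(F_N)$.

\begin{proposition}\label{prop:sub}
Let $F\in\Pol_d$, and let $N\subset\omega(F)$ be a $\VI$-submodule generated in finite degrees. Then $Q=\omega(F_N)/N$ has level $\le d-1$.
\end{proposition}
\begin{proof}
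Suppose that $F$ has degree $\le s$ and that $N$ is generated in degrees $\le t$. Call $z\in Q(Y)$ \emph{basic} if $\dim Y\le t$ and $z$ is the class of a component $y_W$ of some $y\in N(Y)$.

\emph{Step 1: if $\dim Z\ge(s+2)t$, then $Q(Z)$ is spanned by the $g_\star z$ with $z$ basic and $g$ injective.} Taking components commutes with injections. So $F_N(Z,W')$ is spanned by elements $F(f)y_W$, where $y\in N(Y)$, $\dim Y\le t$, and $f\colon(Y,W)\to(Z,W')$ is a morphism of $\VA_d$. Choose $u_0,\dots,u_s\colon Y\to Z$ with kernel $W$ such that the sum $f(Y)+\sum_iu_i(Y)$ is direct. Since $f$ is injective on $W$, the map $f+u_A$ is injective for $A\neq\emptyset$. By \eqref{eq:poly}, $F(f)$ is a combination of these $F(f+u_A)$.

\emph{Step 2: there is an $r_0$ such that each basic $z\in Q(Y)$ satisfies $\fc(V)\cdot z=0$ for all $V$, for some $(d-1)$-ideal $\fc\subset P_Y$ with at most $r_0$ factors.} Let $z$ be the class of $y_W$. By Lemma~\ref{lem:level}(a), $z$ is killed by $\fp_W^{s+1}$. Since $y\in N(Y)$, the element $z$ is also the class of $-\sum_{W'\ne W}y_{W'}$. So it is killed by $\prod_{W'\neq W}\fp_{W'}^{s+1}$ as well. Here $W'$ runs over $d$-dimensional subspaces of $Y$. By \eqref{eq:sum},
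\[
\fc:=\prod_{W'\ne W}\fp_{W\cap W'}^{2s+1}\ \subset\ \prod_{W'\neq W}\big(\fp_W^{s+1}+\fp_{W'}^{s+1}\big)\ \subset\ \fp_W^{s+1}+\prod_{W'\ne W}\fp_{W'}^{s+1}.
\]
Thus $\fc$ is a $(d-1)$-ideal that kills $z$. Its number of factors is bounded in terms of $q$, $s$ and $t$.

\emph{Step 3: conclusion.} Let $z$ and $\fc=\fp_{W_1}\cdots\fp_{W_r}$ be as in Step 2. Let $g=(f,\phi)\colon Y\to X\oplus V$ be injective, with $\dim V\ge t+2r_0$. We claim that the ideal $\prod_j\fp_{f(W_j)}(V)$ of $P_X(V)$ kills $g_\star z$.

This ideal is generated by the products $\prod_j([\lambda_jv_j]-1)$ with $\lambda_j\in f(W_j)^\perp$. Given such a product, choose $w_1,\dots,w_r\in V$ independent modulo $\phi(Y)+\langle v_1,\dots,v_r\rangle$, and substitute
\[
[\lambda_jv_j]-1=\big([\lambda_j(v_j+w_j)]-1\big)-[\lambda_jv_j]\big([\lambda_jw_j]-1\big).
\]
We see that the ideal is generated by those products in which the $v_j$ are independent modulo $\phi(Y)$. For such $v_j$, let $h\colon Y\oplus\aF^r\to X\oplus V$ extend $g$ and send the $j$th basis vector $e_j$ to $(0,v_j)$. Then $h$ is injective, and
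\[
\prod_j([\lambda_jv_j]-1)\;g_\star z=h_\star\Big(\prod_j\big([(\lambda_j\circ f)e_j]-1\big)\cdot z\Big).
\]
The right side is zero because $\lambda_j\circ f\in W_j^\perp$. This proves the claim.

Let $\fb\subset P_X$ be the product of the $\fp_U^{r_0}$ over all $U\subset X$ of dimension $<d$. By the claim and Step 1, $\fb(V)$ kills $Q(X\oplus V)$ for $\dim V\gg0$.
\end{proof}

\subsection{An Artin--Rees lemma}
A {\bf symmetric ideal} of a tensor algebra is a graded two-sided ideal that is stable under permutations of the tensor factors. The symmetric ideals of the tensor algebra on $\bk^\ell$ are the submodules of the $\mathrm{FI}_\ell$-module freely generated in degree zero. So they are finitely generated, by the noetherianity of $\mathrm{FI}_\ell$-modules over noetherian rings \cite[\S7.1]{SS}.

Fix $X$, and put $R=P_X(\aF)=\bk[X^*]$. Then $P_X(\aF^i)=R^{\otimes i}$, so $\bT=\bigoplus_iP_X(\aF^i)$ is the tensor algebra on $R$. We identify a $\VI$-submodule of $P_X$ with the sum of its values on the spaces $\aF^i$. The power $\fp_W^n$ is still taken in the group algebras, and not in $\bT$. Put $J_W=\fp_W(\aF)\subset R$. For a symmetric ideal $\fc\subset\bT$, let $J_W*\fc$ be the symmetric ideal spanned by the permutations of the tensors $z\otimes c$ with $z\in J_W$ and $c\in\fc$ homogeneous.

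\begin{lemma}\label{lem:AR}
Assume that $p$ is nilpotent in $\bk$. Let $\fc\subset\bT$ be a symmetric ideal, and let $W_1,\dots,W_r\subset X$. Then for $n\gg0$,
\[
\fc\cap\fp_{W_1}^n\cap\cdots\cap\fp_{W_r}^n\subset J_{W_r}*(\cdots*(J_{W_1}*\fc)).
\]
\end{lemma}
\begin{proof}
By induction we may assume that $r=1$. Put $W=W_1$ and $J=J_W$, a free $\bk$-module of finite rank. Let $\bT'$ be the tensor algebra on $R\oplus J$. Give it a second grading, the weight, in which the first summand has weight $0$ and the second has weight $1$. The sum map $R\oplus J\to R$ induces $\pi\colon\bT'\to\bT$. The image of the weight $m$ part is the span $J^{(m)}$ of the pure tensors with at least $m$ factors in $J$.

Let $\fc'$ be the span of the bihomogeneous elements of $\pi^{-1}(\fc)$. It is a symmetric ideal of $\bT'$, so it has finitely many bihomogeneous generators. Let $m$ exceed their weights. An element of $\fc\cap J^{(m)}$ lifts to an element of $\fc'$ of weight $m$. The lift is a sum of permutations of tensors $z\otimes g$, where $g$ is a generator and $z$ is a pure tensor of positive weight. Applying $\pi$, we find that $\fc\cap J^{(m)}\subset J*\fc$.

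Choose $e$ with $J^e=0$ in $R$. The ideal $\fp_W(\aF^i)$ is the sum of the $i$ ideals $R\otimes\cdots\otimes J\otimes\cdots\otimes R$. A nonzero product of $em$ of these involves at least $m$ different positions. Hence $\fp_W^{em}\subset J^{(m)}$.
\end{proof}

To treat rings in which $p$ is not nilpotent, we use a theorem of Howlett and Lehrer. For a finite $p$-group $U$, put $e_U=|U|^{-1}\sum_{u\in U}u$.

\begin{theorem}[\cite{HL}]\label{thm:HL}
Assume that $p$ is invertible in $\bk$. Let $U$ and $U'$ be the unipotent radicals of two parabolic subgroups of $G=\GL_n(\aF)$ with a common Levi subgroup. Then right multiplication by $e_U$ is an isomorphism $\bk[G]e_{U'}\to\bk[G]e_U$. In particular, $e_U\in\bk[G]e_{U'}e_U$.
\end{theorem}

The next proposition converts relations $a\cdot m=0$ into relations $a_\star m=0$.

\begin{proposition}\label{prop:compare}
Fix an integer $b$ and an ideal $\fb=\fp_{W_1}\cdots\fp_{W_r}\subset P_X$. Put $K_n=\cI(X)\cap\bigcap_j\fp_{W_j}^n$. There are integers $n\ge 1$ and $b'$ with the following property. If $M$ is a $\VI$-module and $m\in M(X)$ satisfies $\fb(V)\cdot m=0$ for $\dim V\ge b$, then $a_\star m=0$ for all $a\in K_n(V)$ with $\dim V\ge b'$.
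\end{proposition}
\begin{proof}
It is enough to treat the universal pair $(M,m)$, namely the quotient of $\cI(X)$ by the given relations on $m=[\id]$. This $M$ is finitely generated, so $\Gamma(M)$ is finitely supported. It therefore suffices to prove the following: if $M$ is finitely generated and $\fb(V)\cdot m$ is torsion for all $V$, then there is an $n$ such that $a_\star m$ is torsion for all $V$ and all $a\in K_n(V)$.

\emph{Case 1: $p$ is nilpotent.} An injection $X\to\aF^i$ stays injective when coordinates are added, so $\cI(X)$ is a symmetric ideal of $\bT$. Apply Lemma~\ref{lem:AR} to it. For $n\gg0$, every element of $K_n$ is a sum of permutations of tensors $z\otimes[g]$, where $g\colon X\to\aF^i$ is injective and $z\in J_{W_1}\otimes\cdots\otimes J_{W_r}\subset\fb(\aF^r)$. The element $(z\otimes[g])_\star m$ is the image of $z\cdot m$ under the injection
\[
X\oplus\aF^r\to\aF^r\oplus\aF^i,\qquad(x,v)\mapsto(v,g(x)).
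\]
So it is torsion.

\emph{Case 2: $p$ is invertible.} We may assume that $M$ is torsion-free, and we take $n=1$. The ideals $\fp_{W_j}(V)$ are generated by idempotents, so their intersection is their product. Thus $a\cdot m=0$ for $a\in K_1(V)$. Let $w=\sum a_\phi(0,\phi)_\star m$ be the image of $a_\star m$ in $M(X\oplus V)$. Let $U=\Hom(X,V)$ and $U'=\Hom(V,X)$ be the two opposite unipotent radicals in $\GL(X\oplus V)$. Then $e_Uw=w$.

Each $\phi$ occurring in $a$ is injective, so it has a left inverse $\psi\in U'$. This element carries $(0,\phi)$ to $(\id,\phi)$. Hence $e_{U'}w=e_{U'}(a\cdot m)=0$. So $e_{U'}e_Uw=0$, and Theorem~\ref{thm:HL} gives $w=e_Uw=0$.

\emph{Case 3: general $\bk$.} The elements of $M$ killed by some power of $p$ form a finitely generated submodule, so a single power $p^e$ kills all of them. Then $M\to M/p^eM\oplus M[1/p]$ is injective. Apply the first two cases over $\bk/p^e\bk$ and $\bk[1/p]$. Extension of scalars maps $K_n$ into the corresponding module over the new ring. So for $n\gg0$ both images of $a_\star m$ are torsion, and hence so is $a_\star m$.
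\end{proof}

\begin{corollary}\label{cor:subquotient}
Let $M$ be generated in finite degrees and of level $\le d$, where $d\ge0$. There are a finitely supported $T\subset M$, functors $F_e\in\Pol_e$, and a submodule $N\subset\bigoplus_{e\le d}\omega(F_e)$ that is generated in finite degrees and surjects onto $M/T$. If $M$ is finitely generated, we can take $F_e\in\pol_e$.
\end{corollary}
\begin{proof}
Choose generators $m_\alpha\in M(X_\alpha)$, finitely many if possible, with each $X_\alpha$ among $\aF^0,\dots,\aF^{t_0(M)}$. For each of these finitely many spaces, take a $d$-ideal from the definition of level and apply Proposition~\ref{prop:compare}. Let $K^\alpha\subset\cI(X_\alpha)$ be the resulting submodule. Then $T=\sum_\alpha (K^\alpha)_\star m_\alpha$ is finitely supported, and $N=\bigoplus_\alpha\cI(X_\alpha)/K^\alpha$ surjects onto $M/T$.

By the definition of $K^\alpha$, the module $N$ embeds in a direct sum of modules $P_{X_\alpha}/\fp_W^n$ with $\dim W\le d$. Only finitely many isomorphism types occur in this sum. Now apply Example~\ref{ex:standard}.
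\end{proof}

\subsection{The embedding theorem and the shift theorem}

\begin{theorem}[The embedding theorem]\label{thm:embed}
Let $M$ be presented in finite degrees and of level $\le d$, where $d\ge0$. There is a map $M\to I$ to a polynomially semi-induced module of level $\le d$ whose kernel is finitely supported, and whose cokernel is presented in finite degrees and of level $\le d-1$. If $M$ is finitely generated, we can take $I$ finitely generated.
\end{theorem}
\begin{proof}
We use induction on $d$. Dividing $M$ by a finitely supported submodule is harmless. So by Corollary~\ref{cor:subquotient} we may assume that $M=N_1/N_0$, where
\[
N_0\subset N_1\subset L'\oplus\omega(F).
\]
Here $F\in\Pol_d$, the module $L'$ is polynomially semi-induced of level $\le d-1$, and $N_1$ is generated in finite degrees. Since $t_1(M)<\infty$, the module $N_0$ is also generated in finite degrees.

For $i=0,1$, let $\overline N_i$ be the projection of $N_i$ to $\omega(F)$. Put $F^i=F_{\overline N_i}$ and $L_i=L'\oplus\omega(F^i)$, so that $N_i\subset L_i$ and $F^0\subset F^1$. The module $L_i/N_i$ is an extension of $\omega(F^i)/\overline N_i$ by a quotient of $L'$. By Proposition~\ref{prop:sub}, it has level $\le d-1$. Consider the exact sequence
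\[
0\to L_0/N_0\to L_1/N_0\to\omega(F^1/F^0)\to0.
\]
Its first term is presented in finite degrees, by Proposition~\ref{prop:reg}. So there is a map $\beta\colon L_0/N_0\to I'$ with finitely supported kernel, where $I'$ is polynomially semi-induced of level $\le d-1$. For $d>0$ this is the induction hypothesis, and for $d=0$ we take $I'=0$.

Push the sequence out along $\beta$ to obtain
\[
0\to I'\to I\to\omega(F^1/F^0)\to0.
\]
Then $I$ is polynomially semi-induced of level $\le d$. The map $L_1/N_0\to I$ has the same kernel and cokernel as $\beta$. So the composite $M\subset L_1/N_0\to I$ has finitely supported kernel. Its cokernel is an extension of a quotient of $I'$ by a quotient of $L_1/N_1$, and hence has level $\le d-1$. The cokernel is presented in finite degrees by Proposition~\ref{prop:reg}. If $M$ is finitely generated, every module in this construction can be taken finitely generated.
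\end{proof}

\begin{theorem}[The shift theorem]\label{thm:shift}
Let $M$ be presented in finite degrees and of level $\le d$; for example, one can take $d=t_0(M)$. There is a complex
\[
I^\bullet\colon\quad0\to M=I^0\to I^1\to\cdots\to I^{d+1}\to0
\]
with the following properties.
\begin{enumerate}
\item For $i\ge1$, the module $I^i$ is polynomially semi-induced of level $\le d+1-i$. It is finitely generated if $M$ is.
\item Each $\rH^i(I^\bullet)$ is finitely supported.
\item If $\dim X>\max_i\deg\rH^i(I^\bullet)$, then $\Sigma^XI^\bullet$ is exact, and $\Sigma^XI^i$ is polynomially semi-induced for $i\ge1$.
\end{enumerate}
\end{theorem}
\begin{proof}
Put $C^0=M$. For $1\le i\le d+1$, apply Theorem~\ref{thm:embed} to get a map $C^{i-1}\to I^i$ whose cokernel $C^i$ has level $\le d-i$. Splice these maps together. For $i\le d$, the module $\rH^i(I^\bullet)$ is the kernel of $C^i\to I^{i+1}$. The module $\rH^{d+1}(I^\bullet)=C^{d+1}$ has level $\le-1$. This proves (a) and (b). Part (c) follows from the exactness of $\Sigma^X$ and Lemma~\ref{lem:basic}(c).
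\end{proof}

\begin{remark}\label{rem:recover}
Suppose that $p$ is invertible. By Lemma~\ref{lem:basic}(b), the modules $\Sigma^XI^i$ with $i\ge1$ are semi-induced, and so homology acyclic. When $\Sigma^XI^\bullet$ is exact, it follows that $\Sigma^XM$ is homology acyclic. It is then semi-induced by \cite[Proposition~3.10]{Nag}.
\end{remark}

\section{Consequences of the shift theorem}\label{sec:consequences}

\subsection{Local cohomology and regularity}

\begin{proposition}\label{prop:lc}
In the setting of Theorem~\ref{thm:shift}, we have $\rR^i\Gamma(M)\cong\rH^i(I^\bullet)$ and $\reg M<\infty$.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:gamma}(b), $\rR\Gamma(I^i)=0$ for $i\ge1$. So $\rR\Gamma(M)\cong\rR\Gamma(I^\bullet)$. The cohomology of $I^\bullet$ is finitely supported, so $\rR\Gamma(I^\bullet)\cong I^\bullet$ by Lemma~\ref{lem:gamma}(a). The modules $\rH^i(I^\bullet)$, and the $I^i$ with $i\ge1$, have finite regularity. Breaking $I^\bullet$ into short exact sequences shows that $M$ does too.
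\end{proof}

\begin{proof}[Proof of Theorems~\ref{intro:shift} and~\ref{intro:reg}]
By Theorem~\ref{thm:shift} and Proposition~\ref{prop:lc}, it remains to bound $\reg M$ and $\max_i\deg\rR^i\Gamma(M)$ in terms of $q$ and $t$. Neither number changes if we regard $M$ as a $\VI$-module over $\mathbb{Z}$. For the first, use the bar complex. For the second, note that the proof of Proposition~\ref{prop:lc} applies over $\mathbb{Z}$ to the same complex $I^\bullet$.

Suppose that there is no bound. Choose modules $M_j$, over various noetherian rings, with $t_0(M_j),t_1(M_j)\le t$ and with one of the two numbers tending to infinity. The $\VI$-module $\bigoplus_jM_j$ over $\mathbb{Z}$ is presented in finite degrees, so both numbers are finite for it. Each $M_j$ is a direct summand, which is a contradiction.
\end{proof}

\begin{example}[No linear bound]\label{ex:quadratic}
Let $\bk=\mathbb{F}_p$ and $X=\aF^t$, with $t>2(q-1)$. Let $H_1,\dots,H_t\subset X$ be the coordinate hyperplanes. Define $K$ and $M$ by the exact sequence
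\[
0\to K\to\bigoplus_{j=1}^t\fp_{H_j}^t\xrightarrow{(x_j)\mapsto(x_j-x_{j+1})}P_X^{\oplus(t-1)}\to M\to0.
\]
The module $\fp_{H_j}^t$ is spanned by the elements $[\phi]\prod_{i=1}^t([\lambda v_i]-1)$ with $\lambda\in H_j^\perp$. So it is generated in degrees $\le2t$. Therefore $t_0(M)\le t$, $t_1(M)\le2t$, and $t_0(K)\le\max(2t,t_2(M))$.

Let $\fm(V)$ be the augmentation ideal of $\bk[V]$. Then $K=\bigcap_j\fp_{H_j}^t=(\fm^t)^{\otimes t}$, which surjects onto $\fm^{t^2}$ by multiplication. The module $\fm^{t^2}$ is nonzero, but it vanishes on $V$ when $(q-1)\dim V<t^2$. Hence $t_0(K)\ge t^2/(q-1)>2t$, and so $t_2(M)\ge t^2/(q-1)$.
\end{example}

\subsection{Growth of dimension}

\begin{proof}[Proof of Theorem~\ref{intro:dim}]
Let $F\in\pol_d$, and put $G(U)=F(\aF^d\oplus U,\aF^d)$. The decomposition of the polynomial functor $G$ into cross-effects shows that $\dim G(\aF^n)=g(n)$ for all $n\ge0$, for some $g\in\mathbb{Q}[x]$. Hence for all $n\ge0$,
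\begin{equation}\label{eq:dim}
\dim\omega(F)(\aF^n)=g(n-d)\prod_{i=0}^{d-1}\frac{q^n-q^i}{q^d-q^i}.
\end{equation}
Now take the Euler characteristic of $I^\bullet(\aF^n)$. By \eqref{eq:dim} and Proposition~\ref{prop:lc}, there is an $h\in\mathbb{Q}[x,y]$ such that for all $n\ge0$,
\[
\dim M(\aF^n)=h(n,q^n)+\sum_i(-1)^i\dim\rR^i\Gamma(M)(\aF^n).
\]
The sum vanishes for $n\gg0$. For a $\VA$-module it always vanishes, by Lemma~\ref{lem:gamma}(b).
\end{proof}

\begin{example}[A filtration does not suffice]\label{ex:nofiltration}
Let $\bk=\aF$, and let $M(V)$ be the kernel of the map $\bk[V\setminus0]\to V$, $[v]\mapsto v$. If $\dim X=a$, then $\dim\Sigma^XM(\aF^n)=q^{n+a}-1-n-a$. Suppose that $\Sigma^XM$ is polynomially semi-induced. By \eqref{eq:dim}, only $d=0$ and $d=1$ can occur in its filtration. So its dimension is $g_0(n)+g_1(n)(q^n-1)$, for polynomials $g_0$ and $g_1$ with $g_0(n)\ge0$ for all $n\ge0$. Comparing the two formulas shows that $g_1=q^a$ and $g_0(n)=q^a-1-a-n$, a contradiction.
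\end{example}

\subsection{The Krull filtration}
In this subsection $\bk$ is a field of characteristic $p$, and $\cA$ is either of the categories in Theorem~\ref{intro:krull}. A finitely generated $\VA$-module is finitely generated and torsion-free as a $\VI$-module. Let $\cA_d\subset\cA$ be the Serre subcategory of objects of level $\le d$. In both cases $\cA_{-1}=0$ and $\cA=\bigcup_d\cA_d$.

\begin{lemma}\label{lem:residual}
Let $F$ be a finitely generated functor on $\VA_d$. For each pair $(V,W)$, there is a quotient $F'\in\pol_d$ of $F$ with $F'(V,W)=F(V,W)$. Moreover, $\pol_d$ is the category of functors of finite length on $\VA_d$.
\end{lemma}
\begin{proof}
Let $F^{(s)}\subset F$ be the sum of the images of the operators on the left side of \eqref{eq:poly}. This set of operators is stable under composition with morphisms on either side. So the $F^{(s)}$ form a decreasing chain of subfunctors, and $F/F^{(s)}$ has degree $\le s$. Also, $F^{(s)}(V,W)$ is spanned by the values of these operators on finitely many generators $y_i\in F(Y_i,W_i)$. The augmentation ideal of each $\bk[\Hom(Y_i/W_i,V)]$ is nilpotent, so $F^{(s)}(V,W)=0$ for $s\gg0$. This proves the first assertion.

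If $F$ has finite length, the chain stabilizes, so $F^{(s)}=0$ for some $s$. Conversely, let $F\in\pol_d$ have degree $\le s$. By Lemma~\ref{lem:basic}(a), a subfunctor of $F$ is determined by its values in dimensions $\le d+s$. So $F$ has finite length.
\end{proof}

\begin{proposition}\label{prop:equiv}
The functor $\omega\colon\pol_d\to\cA_d/\cA_{d-1}$ is an equivalence.
\end{proposition}
\begin{proof}
The functor is exact, and it kills no nonzero object by Lemma~\ref{lem:level}(b). So it is faithful and reflects isomorphisms. By Proposition~\ref{prop:sub}, every subobject of $\omega(F)$ in $\cA_d/\cA_{d-1}$ comes from a subfunctor of $F$. In particular, the graph of a morphism $\omega(F)\to\omega(F')$ comes from some $F''\subset F\oplus F'$. The projection $F''\to F$ is then an isomorphism, so $F''$ is the graph of a map $F\to F'$. Thus $\omega$ is full, and its essential image is closed under subquotients.

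It remains to show that each $M\in\cA_d$ is a subquotient of some $\omega(F)$ modulo $\cA_{d-1}$. For $\VI$-modules, this is Corollary~\ref{cor:subquotient}. Let $M$ be a $\VA$-module, and let $m\in M(X)$. Since $M$ is torsion-free, there is a $d$-ideal $\fb=\fp_{W_1}\cdots\fp_{W_r}$ with $\fb(V)\cdot m=0$ for all $V$. Applying the projection $X\oplus V\to V$ gives $a_\star m=0$ for $a\in\fb(V)$. Lemma~\ref{lem:AR} with $\fc=\bT$ gives, for $n\gg0$,
\[
\bigcap_j\fp_{W_j}^n\subset J_{W_r}*(\cdots*(J_{W_1}*\bT))\subset\fb.
\]
So the $\VA$-submodule generated by $m$ is a subquotient of $\bigoplus_jP_X/\fp_{W_j}^n$. Let $m$ run over a finite set of generators, and apply Example~\ref{ex:standard}.
\end{proof}

\begin{lemma}\label{lem:infinite}
If $e\ge1$ and $F\in\pol_e$ is nonzero, then $\omega(F)$ has infinite length in $\cA/\cA_{e-2}$.
\end{lemma}
\begin{proof}
Define a functor on $\VA_{e-1}$ by
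\[
\widetilde F(V,H)=\bigoplus_{W\supset H}F(V,W)\subset\omega(F)(V),
\]
where morphisms act as they do on $\omega(F)$. It is finitely generated by Lemma~\ref{lem:basic}(a). Let $\theta\colon\omega(F)\to\omega(\widetilde F)$ send $y\in F(V,W)$ to the sum of its copies in the $\widetilde F(V,H)$, over all hyperplanes $H$ of $W$. This map is injective. It commutes with every linear map $f$. This is clear on $F(V,W)$ if $f|_W$ is injective, and otherwise both composites kill $F(V,W)$.

Let $N\subset\omega(F)$ be a nonzero submodule, and choose $V$ with $N(V)\neq0$. By Lemma~\ref{lem:residual}, $\widetilde F$ has a quotient $F'\in\pol_{e-1}$ that agrees with it on the pairs $(V,H)$, which are all isomorphic. The map $N\to\omega(F')$ induced by $\theta$ is then nonzero. Let $N'$ be its kernel. By Lemma~\ref{lem:level}, $N/N'$ has level exactly $e-1$, while $N$ has level exactly $e$. So $N'\neq0$ and $N/N'\notin\cA_{e-2}$. Iterating from $N=\omega(F)$ gives an infinite descending chain whose successive quotients are nonzero in $\cA/\cA_{e-2}$.
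\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro:krull}]
We show that $\cK_d=\cA_d$ by induction on $d$, starting from $d=-1$. By Lemma~\ref{lem:residual} and Proposition~\ref{prop:equiv}, every object of $\cA_j/\cA_{j-1}$ has finite length, for every $j\ge0$. In particular, $\cA_d\subset\cK_d$.

Now let $M$ have level exactly $e>d$. Modulo $\cA_{e-1}$, it is isomorphic to $\omega(F)$ for some nonzero $F\in\pol_e$. Objects of $\cA_{e-1}$ have finite length modulo $\cA_{e-2}$. So Lemma~\ref{lem:infinite} shows that $M$ has infinite length modulo $\cA_{e-2}$. Since $\cK_{d-1}=\cA_{d-1}\subset\cA_{e-2}$, it follows that $M\notin\cK_d$.

Thus the Krull dimension equals the level, and the equivalence is Proposition~\ref{prop:equiv}. Finally, $P_{\aF^d}$ is generated in degrees $\le d$ and contains $\cI(\aF^d)$ as a $\VI$-submodule. So it has level exactly $d$, by Lemma~\ref{lem:level}.
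\end{proof}

\begin{remark}\label{rem:djament}
Djament's conjecture \cite{Dj1} concerns the category $\mathcal F$ of all $\VA$-modules over $\aF$. It asserts that $\omega$ induces an equivalence from the locally finite functors on $\VA_d$ to $\cK_d(\mathcal F)/\cK_{d-1}(\mathcal F)$, where the Krull filtration is now by localizing subcategories. Since $\mathcal F$ is locally noetherian, both sides are locally noetherian categories. Their noetherian objects form $\pol_d$ and $\cK_d/\cK_{d-1}$ respectively. A locally noetherian category is the ind-completion of its noetherian objects \cite{Gab}, and $\omega$ commutes with colimits. So the conjecture follows from Theorem~\ref{intro:krull}.
\end{remark}

\end{document}
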